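\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\pd}{\partial}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Global well-posedness of the Vlasov--Poisson--Dougherty system]
{McKean--Vlasov diffusion and the global well-posedness of the
Vlasov--Poisson--Dougherty system:\\
conditional moments and large-data classical solutions}
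\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study kinetic Fokker--Planck equations whose drift and diffusion are
determined by the local mean velocity and the local temperature of the solution.
The main example is the Dougherty collision model with constant collision
frequency, which conserves mass, momentum and energy and satisfies an
$H$-theorem. We prove that it has a unique global classical solution on the
torus for initial data of arbitrary size whose velocity tail is comparable to
$|v|^{-K}$, with $K>d+2$. This holds in every dimension $d$ and, when $d=3$, also
in the presence of a self-consistent Poisson field of either sign. If the
diffusion matrix is bounded, as in the isothermal model with strong local
alignment, the same conclusion holds for all sufficiently regular sub-Gaussian
data with positive density. The proof views the equation as a McKean--Vlasov
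diffusion whose coefficients are conditional moments. We estimate their
numerator and denominator together, and obtain a differential inequality of
Osgood type which excludes both vacuum and infinite temperature.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The subject of this paper is the Cauchy problem for a class of kinetic models of
gases and plasmas, in which collisions drive the velocity distribution at each
point towards a Gaussian determined by the local state of the gas. The prototype
was proposed by Dougherty \cite{Dou}, who modified the linear operator of Lenard
\& Bernstein \cite{LB} so that it conserves momentum and energy. It is a standard
substitute for the Landau operator; see Villani's survey \cite{Vil}. Related
equations appear in rarefied gas dynamics \cite{MM}, in turbulence modelling
\cite{Pope} and in the theory of flocking \cite{KMT}.

More precisely, we consider the following problem for a nonnegative function
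$f=f(t,x,v)$, where $t\geq0$, $x\in\T^d:=\R^d/\mathbb{Z}^d$ and $v\in\R^d$:
\begin{subequations}\label{eq:model}
\begin{align}
\pd_t f+v\cdot\nabla_x f+E_f\cdot\nabla_v f
 &=\nabla_v\cdot\big(\cA(\Sigma_f)\nabla_v f+(v-u_f)f\big),\\
E_f=-\chi\nabla_x\phi,\qquad -\Delta_x\phi&=\rho_f-\int_{\T^d}\rho_f\dd x,\\
f(0,\cdot,\cdot)&=f_0.
\end{align}
\end{subequations}
Here $\chi\in\R$ is a coupling constant, and the density, the mean velocity and
the velocity covariance are
\begin{equation}\label{eq:moments}
\rho_f:=\int f\dd v,\qquad
u_f:=\frac{\int v f\dd v}{\int f\dd v},\qquad
\Sigma_f:=\frac{\int (v-u_f)\otimes(v-u_f)f\dd v}{\int f\dd v}.
\end{equation}
The temperature is $\theta_f:=\frac1d\tr\Sigma_f$, and $\cA$ is a given smooth
map of the cone of symmetric positive definite matrices into itself. The choice
$\cA(\Sigma_f)=\theta_f\I$ is Dougherty's model, and $\cA\equiv\I$ is the
isothermal model with strong local alignment. We have set the collision
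frequency equal to $1$; any other constant value is reduced to this one by
rescaling $t$ and $v$.

Large-data global weak solutions were constructed by Karper, Mellet \& Trivisa
\cite{KMT} for local alignment, and by Choi, Hwang \& Yoo \cite{CHY} for models
with variable temperature. Global classical solutions are known near a
Maxwellian; see Choi \cite{Choi} and Liao \& Yang \cite{LY}. Far from
equilibrium, the well-posedness results known to us concern models in which the
dependence on $u_f$ and $\Sigma_f$ has been removed or weakened. Bouchut
\cite{Bou} treated the Vlasov--Poisson--Fokker--Planck system with a fixed heat
bath. Imbert \& Mouhot \cite{IM} and Anceschi \& Zhu \cite{AZ} allowed the rate
of relaxation to a fixed Maxwellian to depend on $\rho_f$. Shvydkoy \cite{Shv}
considered alignment which is averaged in space, and Bossy, Jabir \& Talay
\cite{BJT} a drift which is the conditional expectation of a bounded function.
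For the BGK equation the analogous problem was solved by Perthame \& Pulvirenti
\cite{PP}. There, free streaming of the initial datum bounds the density from
below whatever the values of $u_f$ and $\theta_f$. No such bound is available
for \eqref{eq:model}: a large drift or temperature can empty a region of space,
and in a nearly empty region the quotients \eqref{eq:moments} can be large. To
our knowledge, the existence of large-data global classical solutions to
\eqref{eq:model} has remained open, even for $\cA\equiv\I$ and $\chi=0$.

The aim of the paper is to prove that such solutions exist and are unique. If
$\cA$ is bounded, we do so for all sufficiently regular sub-Gaussian data without
vacuum. If $\cA$ grows linearly, as it does in Dougherty's model, we do so for
data whose tail is comparable to a power of $|v|$. Neither case involves a
smallness or symmetry assumption.

Our starting point is an idea of S\"uli \& Yahiaoui \cite{SY}. They write a
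kinetic model of polymeric fluids as a McKean--Vlasov diffusion in which the
stress is a conditional expectation given the position. Being a quotient of two
integrals of the same density, this stress is bounded in terms of the size of the
configuration domain, however small the density may be; hypoellipticity then
provides the compactness needed to handle the quotient. When $f_0$ has unit
mass, \eqref{eq:model} is likewise the Fokker--Planck equation of
\[
\dd X=V\dd t,\qquad
\dd V=\big(E_f(t,X)+\E[V\,|\,X]-V\big)\dd t
+\sqrt{2\cA(\mathrm{Cov}[V\,|\,X])}\dd\beta,
\]
where $\beta$ is a Brownian motion. The conditioned variable now has unbounded
range, so we look for an \emph{effective} range which can take the place of the
bounded domain.

Let $\Theta(t)$ be the largest value of $1+\E[|V|^2\,|\,X=x]$, and let $R(t)^2$
be a constant plus $\int_0^t\Theta$. Apart from the linear friction, collisions
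change a velocity by an amount of order $R$, with Gaussian fluctuations.
Particles which are initially much faster than $R$ therefore cannot be removed.
If $f_0$ is comparable to $|v|^{-K}$ for large $|v|$, they alone provide a
density of order $R^{d-K}$ at every point. On the other hand, the particles
faster than a multiple of $R\sqrt{\log R}$ carry an energy density of order at
most $R^{d+2-K}$. The exponent $K$ cancels in the quotient, and we find that
\[
\frac{\dd}{\dd t}R^2=\Theta\leq CR^2\log R,
\]
which rules out blow-up. This use of the tail to control the denominator is the
main new step. The Poisson field is dealt with by adapting to random
characteristics the decomposition of Pfaffelmoser \cite{Pf} and Schaeffer
\cite{Sch}, in the periodic setting of Batt \& Rein \cite{BR}. The passage from
bounded coefficients to smoothness, through De Giorgi and Schauder estimates,
follows the scheme of \cite{IM,HS}.

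The remaining sections are arranged as follows. Section \ref{sec:statement}
contains the main theorems and a change of variables which removes the friction.
In Section \ref{sec:linear} we solve the equation with given coefficients. In
Section \ref{sec:local} we construct local solutions of the nonlinear problem and
show that they can be continued while the density and the conditional moments are
under control. That control is established in Section \ref{sec:global}. Section
\ref{sec:rough} extends the existence result to measurable data, and Section
\ref{sec:models} relates the results to the classical collision models.

\section{Statement of the Fokker--Planck problem}\label{sec:statement}

We write $\jb{v}:=(1+|v|^2)^{1/2}$. The symbol $|\cdot|$ stands for the Euclidean
norm, the operator norm of a matrix, or the distance to the origin in $\T^d$. We
fix $K>d+2$ and $\alpha\in(0,1)$, and assume throughout that
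\[
\text{either}\quad \chi=0\ \text{ and }\ d\geq1,\qquad
\text{or}\quad \chi\in\R\ \text{ and }\ d=3.
\]

For $\gamma\in(0,3)\setminus\{1,2\}$, let $\cC^\gamma$ be the anisotropic
H\"older space with norm
\[
\|g\|_{\cC^\gamma}:=\sup_x\|g(x,\cdot)\|_{C^\gamma_b(\R^d)}
+\sup_v\|g(\cdot,v)\|_{C^{\gamma/3}(\T^d)},
\]
and let $\cC^0:=L^\infty$. We denote by $\cX^\gamma$ the weighted space with norm
$\|f\|_{\cX^\gamma}:=\|\jb{v}^Kf\|_{\cC^\gamma}$. These spaces satisfy the usual
interpolation inequalities (cf.\ \cite{Lun}). The operators $\nabla_v$ and
$\nabla_v^2$ are bounded from $\cX^{2+\alpha}$ into $\cX^\alpha$, and the
increment $\delta_yf(x,v):=f(x+y,v)-f(x,v)$ satisfies
\begin{equation}\label{eq:increment}
\|\delta_yf\|_{\cX^\alpha}\leq C|y|^{2/3}\|f\|_{\cX^{2+\alpha}}.
\end{equation}
Because $K>d+2$, the vector of moments $m_f:=\int(1,v,v\otimes v)f\dd v$ obeys
\begin{equation}\label{eq:m}
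\|m_f\|_{L^\infty}\leq C\|f\|_{\cX^0},\qquad
\|m_f\|_{C^{\gamma/3}}\leq C\|f\|_{\cX^\gamma}.
\end{equation}
If $f\geq0$ and $\rho_f>0$, each one-dimensional marginal of $f(x,\cdot)/\rho_f(x)$
has a density bounded by $C\|f\|_{\cX^0}/\rho_f(x)$. A probability density on
$\R$ which is bounded by $b$ has variance at least $1/(12b^2)$, and hence
\begin{equation}\label{eq:Sigma}
\Sigma_f\geq c\,\big(\rho_f/\|f\|_{\cX^0}\big)^2\,\I.
\end{equation}

\subsection{Statement of the main theorems}
By a \emph{solution on $[0,t_*)$} we mean a continuous function $f\geq0$ with
$\rho_f>0$, which belongs to $L^\infty(0,t_1;\cX^{2+\alpha})$ for each $t_1<t_*$
and satisfies \eqref{eq:model} in the sense of distributions.

\begin{theorem}\label{thm:main}
Let $0\leq f_0\in\cX^{2+\alpha}$. Suppose that one of the following holds, with
some positive constants $a$, $c_0$, $C_0$, $r_0$:
\begin{itemize}
\item[(a)] $|\cA(\Sigma)|\leq a(1+\tr\Sigma)$ for all $\Sigma$, and
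$f_0(x,v)\geq c_0|v|^{-K}$ whenever $|v|\geq r_0$;
\item[(b)] $|\cA(\Sigma)|\leq a$ for all $\Sigma$, $\rho_{f_0}>0$ on $\T^d$, and
$f_0(x,v)\leq C_0\mathrm{e}^{-c_0|v|^2}$.
\end{itemize}
Then \eqref{eq:model} has a unique solution on $[0,\infty)$. For $t>0$ it is
$C^\infty$ in $(x,v)$ and $C^1$ in $t$. On every bounded time interval, the
functions $\rho_f$, $1/\rho_f$, $u_f$, $\Sigma_f$ and $\Sigma_f^{-1}$ are bounded.
\end{theorem}

\begin{theorem}\label{thm:rough}
Let $0\leq f_0\in\cX^0$ be merely measurable, and suppose that \emph{(a)} holds.
Then there exists a function $f$ which is a solution on $[t_0,\infty)$ for each
$t_0>0$ and attains $f_0$ in the sense of distributions. It has the smoothness
stated in Theorem \ref{thm:main}, and the bounds stated there hold up to $t=0$.
\end{theorem}

\subsection{Removal of the friction term}
We use the classical substitution
\[
s:=1-\mathrm{e}^{-t},\qquad \lambda:=\mathrm{e}^t=\frac1{1-s},\qquad
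w:=\lambda v,\qquad F(s,x,w):=\lambda^{-d}f(t,x,v).
\]
Then $\rho_F=\rho_f$, $u_F=\lambda u_f$ and $\Sigma_F=\lambda^2\Sigma_f$, and
\eqref{eq:model} becomes
\begin{equation}\label{eq:F}
\pd_sF+w\cdot\nabla_xF=A_F:\nabla_w^2F-B_F\cdot\nabla_wF,\qquad F(0)=F_0:=f_0,
\end{equation}
where
\[
A_F:=\lambda^3\cA(\lambda^{-2}\Sigma_F),\qquad B_F:=\lambda u_F+\lambda^2E_F.
\]
The half-line $t\geq0$ corresponds to $0\leq s<1$. We shall work on intervals
$[0,S]$ with $S<1$, and allow all constants to depend on $S$.

The coefficients $A_F$ and $B_F$ do not depend on $w$. In the region where
$\rho_F>0$ and $\Sigma_F>0$, both $A_F$ and $\lambda u_F$ are smooth functions of
$(s,m_F)$, while $E_F$ is the convolution of $\rho_F$ with an integrable kernel.
The coefficients therefore depend on $m_F$ in a locally Lipschitz manner, both in
$L^\infty$ and in $C^{\alpha/3}$.

\section{Existence of solutions to the equation with given coefficients}
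\label{sec:linear}

In this section $A$ and $B$ are given continuous functions on $[0,S]\times\T^d$,
with $A$ symmetric, such that
\begin{equation}\label{eq:AB}
A\geq N^{-1}\I,\qquad \sup_s\|(A,B)(s,\cdot)\|_{C^{\alpha/3}}\leq N.
\end{equation}
We put $\cL:=\pd_s+w\cdot\nabla_x-A:\nabla_w^2+B\cdot\nabla_w$. By the
\emph{backward trajectory} from $(s,x,w)$ we mean a weak solution, for
$0\leq\tau\leq s$, of
\begin{equation}\label{eq:back}
\begin{aligned}
\dd X_\tau&=-W_\tau\dd\tau, & X_0&=x,\\
\dd W_\tau&=-B(s-\tau,X_\tau)\dd\tau+\sqrt{2A(s-\tau,X_\tau)}\dd\beta_\tau,
& W_0&=w.
\end{aligned}
\end{equation}
It exists because the coefficients are continuous and of at most linear growth.
We shall use repeatedly the exponential martingale inequality: if $M$ is a
continuous $\R^d$-valued martingale with $M_0=0$, and the quadratic variation of
each component is at most $q$, then
\begin{equation}\label{eq:mart}
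\PP\big(\sup|M|\geq r\big)\leq 2d\exp\big(-r^2/(2dq)\big).
\end{equation}

\begin{lemma}\label{lem:linear}
Let $F_0\in\cX^{2+\alpha}$, and let $h\in L^\infty(0,S;\cX^\alpha)$ be continuous.
There is a unique continuous $F\in L^\infty(0,S;\cX^{2+\alpha})$ with $\cL F=h$
and $F(0)=F_0$. It satisfies
\begin{align}
\|F\|_{L^\infty(0,S;\cX^{2+\alpha})}
&\leq C_N\big(\|F_0\|_{\cX^{2+\alpha}}+\|h\|_{L^\infty(0,S;\cX^\alpha)}\big),
\label{eq:schauder}\\
F(s,x,w)&=\E\Big[F_0(X_s,W_s)+\int_0^sh(s-\tau,X_\tau,W_\tau)\dd\tau\Big],
\label{eq:FK}\\
\|F(s)\|_{\cX^0}&\leq C\Big(\|F_0\|_{\cX^0}+\int_0^s\|h(\sigma)\|_{\cX^0}
\dd\sigma\Big).\label{eq:max}
\end{align}
The constant in \eqref{eq:max} depends on the coefficients only through
$\sup|A|$ and $\sup|B|$.
\end{lemma}

\begin{proof}
We use the global Schauder theorem of Chaudru de Raynal, Honor\'e \& Menozzi
\cite{CHM}, in the following special case. Suppose that
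$A,\tilde B\in L^\infty(0,S;\cC^\alpha)$, with $A$ uniformly positive definite.
Then for $g_0\in\cC^{2+\alpha}$ and $\tilde h\in L^\infty(0,S;\cC^\alpha)$ the
problem
\[
\pd_sg+w\cdot\nabla_xg=A:\nabla_w^2g+\tilde B\cdot\nabla_wg+\tilde h,\qquad g(0)=g_0,
\]
has a unique solution in $L^\infty(0,S;\cC^{2+\alpha})$. Its norm is at most
$C(\|g_0\|_{\cC^{2+\alpha}}+\|\tilde h\|_{L^\infty(0,S;\cC^\alpha)})$, where $C$
depends only on $d$, $\alpha$, the ellipticity and the norms of the coefficients.

The function $g=\jb{w}^KF$ must solve an equation of this form with an additional
term $\tilde cg$, where $\tilde B$ and $\tilde c$ are bounded in
$L^\infty(0,S;\cC^\alpha)$ in terms of $N$. On an interval of length $\tau$, the
solution with zero initial datum satisfies $\|g\|_\infty\leq\tau\|\tilde h\|_\infty$.
By interpolation, $\tilde h\mapsto g$ thus has small norm on
$L^\infty(0,\tau;\cC^\alpha)$ when $\tau$ is small. The term $\tilde cg$ can
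therefore be included by iteration on short intervals, which proves existence,
uniqueness and \eqref{eq:schauder}.

The identity \eqref{eq:FK} follows by applying It\^o's formula to a mollification
of $F$ in $x$, and removing the mollification using the continuity of
$\nabla_wF$, $\nabla_w^2F$ and $h$. Finally,
$\jb{W_\tau}^{-K}\leq C\jb{w}^{-K}\jb{W_\tau-w}^K$, and the moments of $W_\tau-w$
are bounded in terms of $\sup|A|$ and $\sup|B|$. This gives \eqref{eq:max}.
\end{proof}

Multiplying by a cut-off function of $s$, we deduce from \eqref{eq:schauder} that
\begin{equation}\label{eq:interior}
\|G\|_{L^\infty(s_2,s_3;\cX^{2+\alpha})}\leq
C\big(\|G\|_{L^\infty(s_1,s_3;\cX^\alpha)}+\|\cL G\|_{L^\infty(s_1,s_3;\cX^\alpha)}\big)
\end{equation}
for $s_1<s_2<s_3\leq S$, whenever $G\in L^\infty(s_1,s_3;\cX^{2+\alpha})$ and both
$G$ and $\cL G$ are continuous. Here $C$ depends on $N$ and $s_2-s_1$.

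\section{Existence of local solutions to the nonlinear problem}\label{sec:local}

\subsection{Construction and uniqueness}

\begin{lemma}\label{lem:local}
Let $0\leq F_0\in\cX^{2+\alpha}$, with $\rho_{F_0}>0$, be prescribed at a time
$s_0\leq S$. Then \eqref{eq:F} has a solution on $[s_0,s_0+\tau]$, where $\tau>0$
depends on $F_0$ only through $\|F_0\|_{\cX^{2+\alpha}}$ and $\min\rho_{F_0}$. Two
solutions with the same initial datum coincide.
\end{lemma}

\begin{proof}
Take $s_0=0$ for ease of notation. Let $\mathfrak{B}$ be the set of continuous
moment vectors $m$ on $[0,\tau]\times\T^d$ with
$\sup_s\|m(s)-m_{F_0}\|_{C^{\alpha/3}}\leq\varepsilon$. It is complete in the
supremum norm. By \eqref{eq:Sigma}, if $\varepsilon$ is small then the
coefficients formed from any $m\in\mathfrak{B}$ satisfy \eqref{eq:AB} with a fixed
$N$. Let $F$ be the corresponding solution of $\cL F=0$, which is nonnegative by
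\eqref{eq:FK}, and set $\Phi(m):=m_F$.

By \eqref{eq:schauder}, $F$ is bounded in $\cX^{2+\alpha}$ independently of $m$
and $\tau$. Hence $(\pd_s+w\cdot\nabla_x)F$ is bounded in $\cX^0$, and
\[
|F(s,x,w)-F_0(x,w)|\leq C\jb{w}^{-K}\big(s+\min\{1,(s|w|)^{2/3}\}\big).
\]
Thus $\|\Phi(m)-m_{F_0}\|_\infty\to0$ as $\tau\to0$, uniformly in $m$. Since
$\Phi(m)$ is bounded in $C^{(2+\alpha)/3}$ by \eqref{eq:m}, interpolation shows
that $\Phi$ maps $\mathfrak{B}$ into itself for small $\tau$.

If $\tilde F$, $\tilde A$, $\tilde B$ correspond to a second element $\tilde m$,
then
\[
\cL(F-\tilde F)=(A-\tilde A):\nabla_w^2\tilde F-(B-\tilde B)\cdot\nabla_w\tilde F.
\]
By \eqref{eq:max} and \eqref{eq:m},
\[
\|m_F(s)-m_{\tilde F}(s)\|_\infty\leq C\|F(s)-\tilde F(s)\|_{\cX^0}
\leq C\int_0^s\|m(\sigma)-\tilde m(\sigma)\|_\infty\dd\sigma.
\]
So $\Phi$ is a contraction for small $\tau$, and its fixed point yields a
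solution. The last inequality also applies to any two solutions, and Gronwall's
lemma then gives uniqueness.
\end{proof}

Henceforth $F$ is the maximal solution, defined on $[0,s_*)$ with $s_*\leq1$, and
$\cL$ is the operator with coefficients $A=A_F$ and $B=B_F$. Note that
$\|F(s)\|_\infty\leq\|F_0\|_\infty$ by \eqref{eq:FK}.

\subsection{Smoothness for positive times}

\begin{lemma}\label{lem:smooth}
All derivatives of $F$ with respect to $(x,w)$ belong to
$L^\infty_{\rm loc}((0,s_*);\cX^{2+\alpha})$. They are continuous for $s>0$, and
so is $\pd_sF$.
\end{lemma}

\begin{proof}
All bounds in this proof are locally uniform in $s\in(0,s_*)$. Suppose that the
$x$-derivatives of $F$ of order at most $k$ are bounded in $\cX^{2+\alpha}$, and
let $G=\pd_x^jF$ with $|j|=k$. Then $h:=\cL G$ is a linear combination of the terms
$\pd_x^iA:\nabla_w^2\pd_x^{j-i}F$ and $\pd_x^iB\cdot\nabla_w\pd_x^{j-i}F$ with
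$0\neq i\leq j$, and
\[
\cL\delta_yG=\delta_yh+\delta_yA:\nabla_w^2G(\cdot+y)-\delta_yB\cdot\nabla_wG(\cdot+y).
\]
Assume that $\|\delta_y\pd_x^iF\|_{\cX^\alpha}\leq C|y|^\gamma$ for all $|i|\leq k$
and some $\gamma\leq1$. Then the right-hand side is $O(|y|^\gamma)$ in
$\cX^\alpha$, and \eqref{eq:interior} gives
$\|\delta_yG\|_{\cX^{2+\alpha}}\leq C|y|^\gamma$.

By \eqref{eq:increment} this applies with $\gamma=2/3$, and a second use of
\eqref{eq:increment} yields $\|\delta_y\delta_yG\|_{\cX^\alpha}\leq C|y|^{4/3}$.
Summing the identity $2\delta_y=\delta_{2y}-\delta_y\delta_y$ over dyadic
multiples of $y$, we get $\|\delta_yG\|_{\cX^\alpha}\leq C|y|$. We may now take
$\gamma=1$, and conclude that $\nabla_xG$ is bounded in $\cX^{2+\alpha}$. By
induction, all $x$-derivatives are bounded in this space.

For the increment $\delta^z$ in the variable $w$ we have
\[
\cL\delta^zG=\delta^z\cL G-z\cdot\nabla_xG(\cdot,\cdot,\cdot+z),\qquad
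\|\delta^zG\|_{\cX^\alpha}\leq C|z|\,\|G\|_{\cX^{2+\alpha}}.
\]
Applying \eqref{eq:interior} with $G=\pd_x^j\pd_w^lF$, by induction on $|l|$ and,
for fixed $|l|$, on $|j|$, we obtain the remaining bounds. Continuity of the
derivatives follows by interpolation, and that of $\pd_sF$ from the equation.
\end{proof}

\subsection{A continuation criterion}
We define the continuous function
\begin{equation}\label{eq:Theta}
\Theta(s):=1+\sup_{x\in\T^d}\frac{\int|w|^2F(s,x,w)\dd w}{\int F(s,x,w)\dd w}.
\end{equation}

\begin{lemma}\label{lem:cont}
Suppose that $\Theta+\rho_F+1/\rho_F\leq N$ for $s\in[0,S]\cap[0,s_*)$. Then
$s_*>S$. Moreover, $\|F\|_{L^\infty(0,S;\cX^0)}$ and, for each $s_1\in(0,S)$,
$\|F\|_{L^\infty(s_1,S;\cX^{2+\alpha})}$ are bounded by constants which depend on
$F$ only through $N$ and $\|F_0\|_{\cX^0}$.
\end{lemma}

\begin{proof}
In both cases (a) and (b), the hypothesis bounds $A$ and $B$. By \eqref{eq:max},
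$F$ is bounded in $\cX^0$, so that $\Sigma_F$ and $A$ are uniformly positive
definite by \eqref{eq:Sigma}. Since $A$ does not depend on $w$, the bounded
function $g=\jb{w}^KF$ solves
\begin{equation}\label{eq:g}
\pd_sg+w\cdot\nabla_xg=\nabla_w\cdot(A\nabla_wg)+\tilde B\cdot\nabla_wg+\tilde h
\end{equation}
with bounded $\tilde B$ and $\tilde h$.

We now use the H\"older estimate of Golse, Imbert, Mouhot \& Vasseur
\cite{GIMV}. It states that a bounded weak solution of \eqref{eq:g} in
$(-r^2,0]\times B_{r^3}\times B_r$, with bounded measurable coefficients and $A$
uniformly positive definite, is H\"older continuous in the cylinder with $r$
replaced by $r/2$. The exponent and the norm depend only on $d$, $r$, the
ellipticity, and the bounds on $g$, $A$, $\tilde B$ and $\tilde h$. These
hypotheses are invariant under Galilean translations, so we may apply the
estimate to
\[
(\sigma,y,z)\mapsto g(s+\sigma,\,x+y+\sigma w,\,w+z)
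\]
for every $(x,w)$ and every $s\geq s_1/4$. It follows that $F(s)$ is uniformly
bounded in $\cX^{\alpha'}$ for such $s$, for some $\alpha'\in(0,\alpha]$.

By \eqref{eq:m}, condition \eqref{eq:AB} now holds for these times with $\alpha'$
in place of $\alpha$. Hence \eqref{eq:interior} bounds $F(s)$ in $\cX^{2+\alpha'}$
for $s\geq s_1/2$. As $2+\alpha'>\alpha$, we can repeat this step with the
exponent $\alpha$ and bound $F(s)$ in $\cX^{2+\alpha}$ for $s\geq s_1$. If
$s_*\leq S$, we take $s_1<s_*$, and Lemma \ref{lem:local} extends $F$ beyond
$s_*$, which is a contradiction.
\end{proof}

\section{Bounds on the conditional moments and existence of global solutions}
\label{sec:global}

It remains to verify the hypothesis of Lemma \ref{lem:cont} for every $S<1$.

\subsection{Preparation of the initial datum}
In case (b) we first show that a Gaussian lower bound appears after a short time.
A probabilistic argument of this kind was used for the Landau equation by
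Henderson, Snelson \& Tarfulea \cite{HST}.

\begin{lemma}\label{lem:gauss}
In case \emph{(b)} there exist $s_1\in(0,s_*)$ and $c,C>0$ such that
\[
c\,\mathrm{e}^{-C|w|^2}\leq F(s_1,x,w)\leq C\mathrm{e}^{-c|w|^2}
\qquad\text{for all }(x,w).
\]
\end{lemma}

\begin{proof}
On $[0,s_*/2]$ the coefficients are bounded and $A$ is uniformly positive
definite. The upper bound follows from \eqref{eq:FK} and \eqref{eq:mart}.

For the lower bound, choose $(x_0,w_0)$ and $r>0$ such that $F_0\geq c$ where
$|x-x_0|\leq r$ and $|w-w_0|\leq r$. Given $(x,w)$, let $\hat x$ be a cubic curve
such that, with $\hat w:=-\hat x'$, the pair $(\hat x,\hat w)$ runs from $(x,w)$
to $(x_0,w_0)$ in time $s_1$ and $|\hat w'|\leq C(s_1)\jb{w}$. By Girsanov's
theorem there is a measure $\QQ$, with
$\E(\mathrm{d}\QQ/\mathrm{d}\PP)^2\leq\mathrm{e}^{C(s_1)\jb{w}^2}$, under which
the backward trajectory from $(s_1,x,w)$ has $W-\hat w$ a martingale. By
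\eqref{eq:mart}, we can choose $s_1\leq s_*/2$, independently of $(x,w)$, so small
that the event $H:=\{\sup|W-\hat w|\leq r\}$ has $\QQ(H)\geq1/2$. On $H$ we have
$F_0(X_{s_1},W_{s_1})\geq c$. The Cauchy--Schwarz inequality gives
$\PP(H)\geq\frac14\mathrm{e}^{-C(s_1)\jb{w}^2}$, and \eqref{eq:FK} completes the
proof.
\end{proof}

The problem \eqref{eq:model} is autonomous, so we may restart it from the
corresponding value of $t$. In case (b) we therefore assume from now on that
\begin{equation}\label{eq:twosided}
c\,\mathrm{e}^{-C|w|^2}\leq F_0(x,w)\leq C\mathrm{e}^{-c|w|^2}.
\end{equation}
For the rest of the section $s\in[0,S]\cap[0,s_*)$. The constants $c$, $C$ depend
only on $S$, $d$, $K$, $\chi$, $a$, $\|F_0\|_{\cX^0}$, and on $c_0,r_0$ in case
(a) or the constants in \eqref{eq:twosided} in case (b).

\subsection{The energy estimate}
This subsection is needed only when $\chi\neq0$, so let $d=3$. The total mass
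$M_0$ is conserved. With $\cK(t):=\frac12\iint|v|^2f\dd v\dd x$, integration by
parts and the continuity equation give
\begin{equation}\label{eq:energy}
\frac{\dd}{\dd t}\Big(\cK+\frac\chi2\|\nabla\phi\|_{L^2}^2\Big)
=\int_{\T^3}\rho_f\big(\tr\cA(\Sigma_f)-\tr\Sigma_f\big)\dd x\leq C(1+\cK).
\end{equation}
These operations are justified by Lemma \ref{lem:smooth}, using a cut-off in $v$
and the inequality $K>d+2$. Since $f$ is bounded, the standard interpolation
inequality gives $\|\rho_f\|_{L^{5/3}}\leq C\cK^{3/5}$. Hence
$\|\nabla\phi\|_{L^2}^2\leq C\|\rho_f\|_{L^{6/5}}^2\leq C\cK^{1/2}$. For either
sign of $\chi$, Gronwall's lemma now yields
\begin{equation}\label{eq:kinetic}
\iint|w|^2F(s)\dd w\dd x+\|\rho_F(s)\|_{L^{5/3}}\leq C.
\end{equation}

The kernel of the field is bounded by $C|x|^{-2}$ on $\T^3$. Splitting the
integral according to the size of $|x-y|$, we have for every $\varrho\geq0$ that
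\begin{equation}\label{eq:field}
\int_{\T^3}\frac{\varrho(y)}{|x-y|^2}\dd y
\leq C\|\varrho\|_{L^\infty}^{4/9}\|\varrho\|_{L^{5/3}}^{5/9}.
\end{equation}

\subsection{The change of velocity along a trajectory}
Let
\[
R(s)^2:=R_0^2+\int_0^s\Theta(\sigma)\dd\sigma,
\]
where $R_0\geq\mathrm{e}$ will be taken large in terms of the constants $c$, $C$.
\emph{None of these constants depends on $R_0$.} We shall use a continuity
argument based on the provisional bounds
\begin{equation}\label{eq:boot}
\Theta(\sigma)\leq R(\sigma)^{2.01},\qquad
\|\rho_F(\sigma)\|_{L^\infty}\leq R(\sigma)^{d+0.01},\qquad 0\leq\sigma\leq s.
\end{equation}
We abbreviate $R(s)$ to $R$, and set
\[
(\varsigma,p):=\big(R,\ \exp(-R^{0.05})\big)\ \text{ in case (a)},\qquad
(\varsigma,p):=\big(1,\ \exp(-R^{2.05})\big)\ \text{ in case (b)}.
\]

\begin{lemma}\label{lem:disp}
There is a constant $C_1\geq1$ such that, if $R_0$ is large enough and
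\eqref{eq:boot} holds, then the backward trajectory from any point $(s,x,w)$
satisfies
\begin{equation}\label{eq:disp}
\PP\big(|W_s-w|\geq r\big)\leq C\mathrm{e}^{-cr^2/\varsigma^2}
+p\,\mathbf{1}_{\{r\leq R^{3/2}\}}\qquad\text{for all }r\geq C_1R.
\end{equation}
\end{lemma}

\begin{proof}
The proof has four steps. Only the first is needed when $\chi=0$.

\textsc{Step 1: The collision terms.} Write $W_s-w=D_u+D_E+M$, where the three
terms come from $\lambda u_F$, from $\lambda^2E_F$ and from the noise in
\eqref{eq:back}. We have $|u_F|\leq\Theta^{1/2}$, so that $|D_u|\leq CR$ by the
Cauchy--Schwarz inequality. Moreover, $|A|\leq C\Theta$ in case (a) and
$|A|\leq C$ in case (b). The quadratic variation of $M$ is thus at most
$C\varsigma^2$, and \eqref{eq:mart} gives
\begin{equation}\label{eq:M}
\PP(|M|\geq r/2)\leq C\mathrm{e}^{-cr^2/\varsigma^2}.
\end{equation}
This proves the lemma if $\chi=0$. In the remaining steps $d=3$.

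\textsc{Step 2: Short time intervals.} By \eqref{eq:kinetic}, \eqref{eq:field} and
\eqref{eq:boot}, on $[0,s]$ we have
\begin{equation}\label{eq:crude}
|E_F|+|B|\leq CR^{1.34},\qquad |A|\leq CR^{0.01}\varsigma^2.
\end{equation}
Let
\[
\Lambda:=R^{0.7},\qquad \ell:=R^{-0.7},\qquad \varepsilon:=R^{-2.2},
\]
and divide $[0,s]$ into at most $2/\ell$ intervals of length at most $\ell$.

Besides the backward trajectory, we consider a weak solution of the forward
equation
\[
\dd Y=Z\dd\sigma,\qquad
\dd Z=B(\sigma,Y)\dd\sigma+\sqrt{2A(\sigma,Y)}\dd\beta,
\]
with initial density $F_0/M_0$. Its density at time $\sigma$ is $F(\sigma)/M_0$.
To see this, test both the law of $(Y,Z)$ and the equation \eqref{eq:F} with
solutions of the backward Kolmogorov problem, which Lemma \ref{lem:linear}
provides after reversal of time and velocity.

We call a trajectory, forward or backward, \emph{steady} on an interval $I$ of the
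partition if its velocity stays within distance $\Lambda$ of the value it has on
entering $I$. The drift changes the velocity on $I$ by at most
$CR^{1.34}\ell\leq\Lambda/2$. By \eqref{eq:mart} and \eqref{eq:crude}, the
probability of not being steady on at least one of the intervals is therefore at
most
\begin{equation}\label{eq:steady}
\frac C\ell\exp\Big(-\frac{c\Lambda^2}{R^{0.01}\varsigma^2\ell}\Big)
=CR^{0.7}\exp\big(-cR^{2.09}/\varsigma^2\big)\leq p,
\end{equation}
provided that $R_0$ is large.

\textsc{Step 3: The field along a curve.} Let $I=[\sigma_0,\sigma_1]$ be an
interval of the partition. Let $\xi:I\to\T^3$ be a deterministic $C^1$ curve with
$|\xi'-w_*|\leq\Lambda$ for some $w_*\in\R^3$. We claim that
\begin{equation}\label{eq:curve}
\int_I|E_F(\sigma,\xi(\sigma))|\dd\sigma\leq C\ell R^{14/15}.
\end{equation}
The left-hand side is at most $CM_0\,\E\int_I|\xi(\sigma)-Y_\sigma|^{-2}\dd\sigma$.
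We split this expression into four parts.

(i) The part where $|\xi(\sigma)-Y_\sigma|\leq\varepsilon$ is at most
$C\ell\varepsilon R^{3.01}=C\ell R^{0.81}$, by \eqref{eq:boot}.

(ii) Consider the part where $|Z_\sigma|\leq2\Lambda$ or
$|Z_\sigma-w_*|\leq7\Lambda$. The integral of $F$ over these velocities is bounded
by $C\Lambda^3$ and by $\rho_F$. By \eqref{eq:field} and \eqref{eq:kinetic}, this
part is at most $C\ell\Lambda^{4/3}=C\ell R^{14/15}$.

(iii) The part where $|\xi(\sigma)-Y_\sigma|>\varepsilon$ and $(Y,Z)$ is not steady
on $I$ is at most $C\ell\varepsilon^{-2}p\leq C\ell$, by \eqref{eq:steady}.

(iv) In the remaining part, $(Y,Z)$ is steady on $I$, $|Z_{\sigma_0}|>\Lambda$ and
$|Z_{\sigma_0}-w_*|>6\Lambda$. Some component of $Z_{\sigma_0}-w_*$ then has
absolute value $b\geq3\Lambda$. The same component of $Y-\xi$ moves monotonically
on $I$, with speed between $b/3$ and $2b$. It therefore goes round the circle at
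most $1+2b\ell$ times. Using it as the variable of integration, we obtain
\[
\int_I\frac{\dd\sigma}{\max\{|\xi(\sigma)-Y_\sigma|,\varepsilon\}^2}
\leq\frac{C(1+b\ell)}{b\varepsilon}\leq\frac{C\ell}{\varepsilon},
\]
because $1/b\leq1/\Lambda=\ell$. By \eqref{eq:kinetic},
$M_0\PP(|Z_{\sigma_0}|>\Lambda)\leq C\Lambda^{-2}$. Hence this part is at most
$C\ell\varepsilon^{-1}\Lambda^{-2}=C\ell R^{0.8}$.

Adding the four bounds proves \eqref{eq:curve}.

\textsc{Step 4: Conclusion.} Suppose that the backward trajectory is steady on
every interval. Then \eqref{eq:curve} applies pathwise to the curve
$\xi(\sigma)=X_{s-\sigma}$, whose velocity is $W_{s-\sigma}$, and summation gives
$|D_E|\leq CR^{14/15}$. Thus $|D_u+D_E|\leq C_1R/2$, for a suitable $C_1$, outside
an event of probability at most $p$. By \eqref{eq:crude} we also have, without
exception, $|D_u+D_E|\leq CR^{1.34}\leq R^{3/2}/2$. Together with \eqref{eq:M},
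these two bounds give \eqref{eq:disp}.
\end{proof}

\subsection{Estimation of the quotient}
We can now compare the numerator and the denominator in \eqref{eq:Theta}.

\begin{lemma}\label{lem:ratio}
If $R_0$ is large enough and \eqref{eq:boot} holds, then
\begin{equation}\label{eq:ratio}
\Theta(s)\leq CR^2\log R,\qquad
c\,\mathrm{e}^{-CR^2}\leq\rho_F(s,x)\leq CR^d\quad\text{for all }x\in\T^d.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:disp} there is a constant $\kappa\geq C_1$ such that
\begin{equation}\label{eq:half}
\PP\big(|W_s-w|\leq\kappa R\big)\geq\tfrac12
\end{equation}
for every starting point. Further, $F(s,x,w)=\E F_0(X_s,W_s)$ implies that
\begin{equation}\label{eq:upper}
F(s,x,w)\leq\sup_{y,\ |z|\geq|w|/2}F_0(y,z)
+\|F_0\|_\infty\,\PP\big(|W_s-w|\geq|w|/2\big).
\end{equation}

\textsc{Case (a).} Take $R_0\geq r_0$. If $2\kappa R\leq|w|\leq3\kappa R$, then
\eqref{eq:half} shows that $\kappa R\leq|W_s|\leq4\kappa R$ with probability at
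least $1/2$. The lower bound on the tail of $F_0$ gives $F(s,x,w)\geq cR^{-K}$ for
such $w$, and so
\begin{equation}\label{eq:den}
\rho_F(s,x)\geq cR^{d-K}.
\end{equation}
Since $pR^{3K/2}\leq C$, the inequalities \eqref{eq:upper} and \eqref{eq:disp}
yield
\[
F(s,x,w)\leq C|w|^{-K}+C\mathrm{e}^{-c|w|^2/R^2}\qquad\text{for }|w|\geq2C_1R.
\]
As $F$ is bounded, it follows that $\rho_F\leq CR^d$. Let
$Q:=\kappa'R\sqrt{\log R}$, where $\kappa'\geq2C_1$ is a constant with
$c\kappa'^2/2\geq K$. Then
\[
\int_{|w|>Q}|w|^2F\dd w\leq CQ^{d+2-K}+CR^{d+2}\mathrm{e}^{-cQ^2/(2R^2)}
\leq CR^{d+2-K}.
\]
Dividing by $\rho_F$ and using \eqref{eq:den}, we arrive at
\[
\frac{\int|w|^2F\dd w}{\int F\dd w}\leq Q^2+C\,\frac{R^{d+2-K}}{R^{d-K}}
\leq CR^2\log R.
\]

\textsc{Case (b).} Applying \eqref{eq:half} with $|w|\leq1$ and using
\eqref{eq:twosided}, we find that $\rho_F\geq c\,\mathrm{e}^{-C_2R^2}$ for a
constant $C_2$. By \eqref{eq:upper} and \eqref{eq:disp},
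\[
F(s,x,w)\leq C\mathrm{e}^{-c|w|^2}+Cp\,\mathbf{1}_{\{|w|\leq2R^{3/2}\}}
\qquad\text{for }|w|\geq2C_1R,
\]
where now $p=\exp(-R^{2.05})$. Again $\rho_F\leq CR^d$. For a sufficiently large
constant $\kappa'$,
\[
\int_{|w|>\kappa'R}|w|^2F\dd w\leq C\mathrm{e}^{-c\kappa'^2R^2/2}+CR^{3(d+2)/2}p
\leq C\mathrm{e}^{-C_2R^2}\leq C\rho_F.
\]
Hence $\Theta(s)\leq CR^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $S<1$. Choose $R_0$ so large that the preceding lemmas apply, that
\eqref{eq:boot} holds strictly at $s=0$, and that the constant in
\eqref{eq:ratio} satisfies
\[
CR^2\log R<R^{2.01}\quad\text{and}\quad CR^d<R^{d+0.01}
\qquad\text{for all }R\geq R_0.
\]
The functions in \eqref{eq:boot} are continuous. By Lemma \ref{lem:ratio}, there
can be no first time at which one of the inequalities in \eqref{eq:boot} becomes
an equality. Therefore \eqref{eq:boot} and \eqref{eq:ratio} hold on all of
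$[0,S]\cap[0,s_*)$. On this interval
\[
\frac{\dd}{\dd s}R^2=\Theta\leq CR^2\log R,\qquad\text{and hence}\qquad
\log R(s)\leq\mathrm{e}^{C}\log R_0.
\]
By \eqref{eq:ratio}, $\Theta+\rho_F+1/\rho_F$ is bounded, and Lemma
\ref{lem:cont} gives $s_*>S$. As $S<1$ was arbitrary, $s_*=1$, which means that
$f$ exists for all $t\geq0$. Uniqueness and smoothness were proved in Lemmas
\ref{lem:local} and \ref{lem:smooth}. The bound on $\Sigma_f^{-1}$ follows from
\eqref{eq:Sigma}.
\end{proof}

\section{Passage to the limit with a mollified initial datum}\label{sec:rough}

In case (a), the bounds of Section \ref{sec:global} depend on $F_0$ only through
$\|F_0\|_{\cX^0}$, $c_0$ and $r_0$. This allows us to dispense with the H\"older
continuity of the initial datum.

\begin{proof}[Proof of Theorem \ref{thm:rough}]
Let $F_0^{(k)}$ be the mollification of $f_0$ in $(x,v)$ at scale $1/k$. These
functions belong to $\cX^{2+\alpha}$, are bounded in $\cX^0$, and satisfy (a) with
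constants independent of $k$. Let $F^{(k)}$ be the corresponding global solutions.
For every $S<1$, Section \ref{sec:global} and Lemma \ref{lem:cont} give the
following bounds, uniformly in $k$:
\begin{itemize}
\item on $[0,S]$, $F^{(k)}$ is bounded in $\cX^0$ and $\rho_{F^{(k)}}$ is bounded
away from zero;
\item on $[s_1,S]$, for each $s_1>0$, $F^{(k)}$ is bounded in $\cX^{2+\alpha}$.
\end{itemize}
The second bound and the equation make the sequence locally equicontinuous for
$s>0$. A subsequence thus converges locally uniformly on
$(0,1)\times\T^d\times\R^d$ to a function $F$ which obeys the same bounds.

By dominated convergence, $m_{F^{(k)}}\to m_F$ pointwise and boundedly on
$(0,S]\times\T^d$. The denominators in \eqref{eq:moments} are bounded below, and
so are the covariances, by \eqref{eq:Sigma}. Hence $A_{F^{(k)}}\to A_F$ and
$B_{F^{(k)}}\to B_F$ in the same sense. These coefficients do not depend on $w$,
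so in the weak form of \eqref{eq:F} all derivatives can be placed on the test
function. We may therefore pass to the limit in every term, including the initial
one. The limit is a solution starting from any positive time, and Lemma
\ref{lem:smooth} gives its smoothness.
\end{proof}

\section{The main theorem and the classical collision models}\label{sec:models}

We close by specializing $\cA$. For $\cA(\Sigma_f)=\theta_f\I$ the collision
operator is
\[
\theta_f\,\nabla_v\cdot\Big(f\,\nabla_v\log\frac{f}{\mathcal{M}_f}\Big),\qquad
\mathcal{M}_f:=\frac{\rho_f}{(2\pi\theta_f)^{d/2}}
\exp\Big(-\frac{|v-u_f|^2}{2\theta_f}\Big),
\]
and for $d=3$ and $\chi>0$ the problem \eqref{eq:model} is the
Vlasov--Poisson--Dougherty system. The right-hand side of the identity in
\eqref{eq:energy} vanishes, so the solution conserves the total energy. Case (a)
of Theorem \ref{thm:main} applies, and includes in particular the
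`kappa' distributions of plasma physics with finite energy, with arbitrary smooth
periodic profiles of positive density, velocity and positive temperature. The data
satisfying (a) form a relatively open and dense subset of the nonnegative cone of
$\cX^{2+\alpha}$, since $f_0+\varepsilon\jb{v}^{-K}$ satisfies (a) for every $f_0$
in that cone and every $\varepsilon>0$.

Case (a) also covers the ellipsoidal operators
$\cA(\Sigma_f)=(1-\eta)\theta_f\I+\eta\Sigma_f$ of \cite{MM} when
$0\leq\eta\leq1$ and the collision frequency is constant. The choice
$\cA(\Sigma_f)=\eta\theta_f\I$, with $\eta>0$, gives the simplified Langevin model
\cite{Pope} with constant turbulence frequency and no mean pressure gradient. For
the local alignment model, where $\cA\equiv\I$, case (b) applies. It yields a
unique global classical solution for every sub-Gaussian datum in $\cX^{2+\alpha}$
with positive density, including data which are compactly supported in $v$.

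Finally, we record what the argument does not give. When $\cA$ grows linearly, the
upper and lower bounds on the tail must have the same exponent, because that is
what makes $K$ cancel in Lemma \ref{lem:ratio}. Large data with Gaussian tails are
therefore not covered for Dougherty's model. Collision frequencies which grow with
the density are not covered either, and uniqueness is not asserted in Theorem
\ref{thm:rough}. Our bounds also grow with time, so they do not imply convergence
to equilibrium.

\end{document}
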